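\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\bJ}{\mathbf J}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}

\title{On the solvability of the Frankl problem in transonic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

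\begin{abstract}
We solve the Frankl problem for the two dimensional steady potential flow equation near any smooth flow past a profile with nondegenerate supersonic bubbles. The profile and the free stream are perturbed, and one arc of the wall under each bubble is left free. If the wall turns along each free arc by more than the sum of the Prandtl--Meyer angles at its ends, then these arcs can be chosen so that the perturbed profile carries a $C^\infty$ flow. If it turns by less along one of them, a nearby flow exists only for a nowhere dense set of perturbations. In particular, an arbitrarily short adjustable arc next to a sonic point of each bubble keeps the flow free of shocks.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A subsonic stream that passes a profile fast enough develops supersonic bubbles on the wall \cite{Bers,CF}. Some profiles carry such a flow without any shock. Examples were obtained by the hodograph method \cite{Cherry,Lighthill} and by numerical design \cite{BGK,Sob}. These flows are exceptional. Morawetz \cite{Mor56} showed that a smooth transonic flow past a symmetric profile cannot be adjusted to small changes of a suitable supersonic arc of the wall, and Cook \cite{Cook} treated profiles without symmetry. We refer to \cite{Chen} for a survey, to \cite{Ang} for a later instability result, and to \cite{CGS,CSW,Mor85} for weak solutions with shocks.

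An explanation had been proposed by Frankl \cite{Frankl} in 1947. Let $\widehat{PQ}$ be the part of the wall under a bubble, and let $E,F$ be the feet of the two characteristics issuing from a point of the sonic line. Frankl argued that the wall outside $\widehat{EF}$ already determines the flow, so that the whole profile is too much data. The \emph{Frankl problem} is to prescribe the free stream and the profile outside an arc $\widehat{EF}$, called the \emph{gap}, and to find the missing arc together with a smooth flow.

For linear equations in the hodograph plane, Morawetz proved uniqueness \cite{Mor54} and the existence of weak solutions \cite{Mor58}. Kuz'min \cite{Kuz01,KuzB,Kuz04} studied perturbation problems for the von K\'arm\'an equation in a modified form, with a velocity distribution in place of the slip condition on $\widehat{PE}$ and $\widehat{FQ}$. For the full equations, Hu and Li \cite{HL} used such velocity data on $\widehat{PE}$ to construct the supersonic patch between the wall and the sonic curve. Their construction was extended to axisymmetric and relativistic flows in \cite{BR,Hu}. These patches are not matched to a subsonic flow. Smooth solutions of mixed type are known for accelerating nozzle flows \cite{Kuz00,WX}, in which the gas crosses the sonic line only once. To our knowledge, no existence theorem has been available for the original nonlinear Frankl problem.

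In this paper we prove such a theorem, for the whole flow field and with the slip condition, and we determine how long the gap has to be. We consider
\begin{align}\label{1.1}
\dv(\rho\nabla\varphi)=0\ \text{ in }\Omega,\qquad \nabla\varphi\cdot n=0\ \text{ on }\pa\Omega,\qquad \nabla\varphi\to U\ \text{ as }|x|\to\infty .
\end{align}
Here $\Omega$ is the exterior of a smooth Jordan curve, $n$ is the unit normal pointing out of $\Omega$, and the potential $\varphi$ has a prescribed circulation $\Gamma$. The pressure $p$ is a constant multiple of $\rho^\gamma$ with $\gamma>1$. The density $\rho>0$ and the sound speed $c=\sqrt{p'(\rho)}$ depend on the speed $q=|\nabla\varphi|$ through Bernoulli's law
\[
q^2+\frac{2c^2}{\gamma-1}=B_0 .
\]
We write $M=q/c$ for the Mach number, $\theta$ for the flow angle and $c_*$ for the critical speed, and we assume $|U|<c_*$. The Prandtl--Meyer angle is
\begin{align}\label{1.2}
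\nu(q)=\int_{c_*}^q\sqrt{\kappa(q')}\,dq'\quad(q\ge c_*),\qquad \kappa=\frac{M^2-1}{q^2}=\frac1{c^2}-\frac1{q^2}.
\end{align}
Note that $\kappa'>0$. We set $\nu=0$ for $q\le c_*$.

We call a flow $\varphi_0$, smooth up to the wall, \emph{regular} if $\{q\ge c_*\}$ is a nonempty finite union of disjoint closed topological discs $B$, the bubbles, with the following properties.
\begin{itemize}
\item $B$ is bounded by an arc $\widehat{PQ}$ of the wall and by a sonic arc which meets the wall only at $P$ and $Q$. On the rest of $B$ one has $q>c_*$.
\item $\det D^2\varphi_0\ne0$ on $B$, and the derivative of $q$ along the wall is not zero at $P$ and $Q$.
\end{itemize}
A gap is an open arc $\widehat{EF}$ whose closure lies in the open arc $\widehat{PQ}$. We call it \emph{long} if, in the flow $\varphi_0$,
\begin{align}\label{1.3}
|\theta(F)-\theta(E)|>\nu(E)+\nu(F),
\end{align}
and \emph{short} if the opposite strict inequality holds. A gap is long exactly when it contains both feet of the characteristics issuing from some sonic point.

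The main difficulty is that characteristics are reflected infinitely often between the wall and the sonic line as they approach $P$ or $Q$. Where the gas accelerates through the sonic line, smooth solutions of the linearized equation are obtained by solving downstream. Where it decelerates, one has to solve upstream. The two solutions disagree in the middle of the bubble. We carry their mismatch to the wall along characteristics, and it arrives inside the gap if \eqref{1.3} holds. This inverts the linearized problem up to a smoothing error. Holmgren's theorem removes the remaining finite dimensional obstruction, and the Nash--Moser theorem gives the nonlinear result.

Several known ideas enter the proof. The one-sided solutions use Friedrichs' symmetric positive systems \cite{Fri} and the acceleration condition exploited by Kuz'min \cite{Kuz00}. Solving a subsonic problem and then a Cauchy problem from the sonic line is the principle of the design method in \cite{Sob}. Condition \eqref{1.3} plays the role of the geometric control condition of \cite{BLR}. For short gaps we use a multiplier of Morawetz's type and a counting argument like that of Mandache \cite{Man}.

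Our main result is the following.

\begin{theorem}\label{thm0}
Let $\varphi_0$ be a regular flow, and choose one gap under each bubble.

{\rm(i)} Suppose that all gaps are long. Then every sufficiently small smooth perturbation of the profile, the free stream and the circulation admits a correction of the profile, supported in the gaps, for which \eqref{1.1} has a $C^\infty$ transonic solution. The correction and the flow depend continuously on the data.

{\rm(ii)} Suppose that one gap is short. Then, for each nearby free stream and circulation, the perturbed profiles which admit such a correction with a flow near $\varphi_0$ form a nowhere dense set. If all gaps are short, the solutions near $\varphi_0$ with given data are determined by finitely many parameters.
\end{theorem}

\begin{remark}\label{r1}
At distance $\delta$ from $P$ along the wall, $\theta-\theta(P)$ is of order $\delta$ and $\nu$ is of order $\delta^{3/2}$. Hence every neighborhood of $P$ or $Q$ contains a long gap. A regular profile with one arbitrarily short adjustable arc per bubble is therefore shock-free on an open set of Mach numbers, angles of attack and circulations. The size of this set depends on the arcs.
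\end{remark}

\begin{remark}\label{r2}
No symmetry and no smallness of the bubbles are assumed. Regular flows past strictly convex profiles exist for every $\gamma>1$; see Subsection \ref{s4.3}. We do not treat equality in \eqref{1.3}, or profiles with a sharp trailing edge.
\end{remark}

Section \ref{s2} introduces hodograph variables and states the results precisely. Section \ref{s3} solves the linearized problem for long gaps. In Section \ref{s4} we return to the nonlinear problem, treat short gaps, and construct regular flows.

\section{Reformulation of the problem and main results}\label{s2}

From now on $\varphi_0$ is a regular flow in $\Omega$, with free stream $U_0$ and circulation $\Gamma_0$. The origin lies inside the profile, and $\tau$ is arclength on $\pa\Omega$.

\subsection{Equations in terms of the hodograph variables}

Let $m(v)=\rho v$ be the mass flux and $A(v)=Dm(v)=\rho(I-c^{-2}v\otimes v)$. For a symmetric matrix field $a$ put
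\[
L_au=\dv(a\nabla u),\qquad \pa_au=a\nabla u\cdot n\ \text{ on }\pa\Omega .
\]
The linearization of \eqref{1.1} at $\varphi_0$ has the coefficient $a_0=A(\nabla\varphi_0)$. Since $a_0n\cdot n=\rho>0$, the whole wall is noncharacteristic.

Under a change of coordinates $x\mapsto x'$ we replace $a$ by $|\det Dx'|^{-1}Dx'\,a\,(Dx')^T$, and we transform right-hand sides as densities. Then $L_a$ and $\pa_a$ keep their form, and $\det a$ is unchanged. In the velocity plane we use the operator
\begin{align}\label{2.1}
\cH=\cof A(v):D_v^2=\rho\big[\pa_q^2+(1-M^2)(q^{-1}\pa_q+q^{-2}\pa_\theta^2)\big],
\end{align}
whose coefficients are analytic. Its characteristics are the curves $\theta\pm\nu(q)=$ const. For each bubble we choose the sign of $\theta$ so that $\theta_P<\theta_Q$, and we label the gap so that $\theta_E<\theta_F$.

\begin{lemma}\label{lem2.1}
The functions $(\theta,q)$ are coordinates on a neighborhood of $B$ in $\overline\Omega$. In them the wall is a graph $q=\hat q(\theta)$, and
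\[
B=\{\theta_P\le\theta\le\theta_Q,\ c_*\le q\le\hat q(\theta)\},\qquad \hat q'(\theta_P)>0>\hat q'(\theta_Q).
\]
The function $\hat\nu=\nu\circ\hat q$ satisfies
\begin{align}\label{2.2}
(\hat\nu')^2=\kappa(\hat q)(\hat q')^2<1\quad\text{on }[\theta_P,\theta_Q].
\end{align}
Moreover $a_0=b_0\diag(-\kappa,1)$ with $b_0>0$. If $\tilde u$ denotes $u$ as a function of the velocity, then in the physical plane
\begin{align}\label{2.3}
L_{a_0}u=-\det(D^2\varphi_0)\,(\cH\tilde u)\circ\nabla\varphi_0 .
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi$ have a nondegenerate Hessian and let $\Phi$ be its local Legendre transform. Then
\begin{align}\label{2.4}
\dv m(\nabla\varphi)=\det(D^2\varphi)\,(\cH\Phi)\circ\nabla\varphi .
\end{align}
A variation $u$ of $\varphi_0$ produces the variation $-\tilde u$ of its transform $\Phi_0$, and $\cH\Phi_0=0$. This proves \eqref{2.3} and the form of $a_0$. The factor $b_0$ is positive because $a_0$ is positive definite on the subsonic side.

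A conormal $(\xi_1,\xi_2)$ of the arc $\widehat{PQ}$ satisfies $\xi_2^2>\kappa\xi_1^2\ge0$. So this arc is a graph over $\theta$, and \eqref{2.2} holds. The sonic arc is immersed in the line $q=c_*$, hence embedded. Thus $(\theta,q)$ is a local diffeomorphism which is injective on $\pa B$. By a degree count it is injective on $B$, and therefore near $B$.
\end{proof}

Inequality \eqref{2.2} is the classical slope condition of \cite{NT}. On the accelerating part of the wall it is condition (1.5) of \cite{HL}. It shows that $\theta\pm\hat\nu(\theta)$ are strictly increasing.

\subsection{The Frankl problem and main results}

We use the weighted norms
\[
\|w\|_{\cX^s}^2=\sum_{|\alpha|\le s}\int_\Omega|x|^{2|\alpha|-1}|\pa^\alpha w|^2dx,\qquad
\|f\|_{\cY^s}^2=\sum_{|\alpha|\le s}\int_\Omega|x|^{2|\alpha|+3}|\pa^\alpha f|^2dx,
\]
and the spaces
\[
\cZ^s=\Big\{(f,g)\in\cY^s\times H^{s+1}(\pa\Omega):\ \int_\Omega f=\int_{\pa\Omega}g\Big\}.
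\]
Let $\cX,\cY,\cZ$ be the intersections over all $s$. In logarithmic polar coordinates, $\cX$ and $\cY$ are copies of $H^\infty$ of a half-cylinder. By the Fourier transform and Seeley's extension operator \cite{Seeley}, all three are tame Fr\'echet spaces in the sense of Hamilton \cite{Ham}.

For a small function $h$ on $\pa\Omega$, put $\Lambda_h(x)=x+\zeta(x)h(\pi x)n(\pi x)$. Here $\pi$ is the nearest point projection onto the wall, and $\zeta$ is a fixed cutoff supported in a collar and equal to $1$ near the wall. Let $\Omega_h=\Lambda_h(\Omega)$. We write potentials on $\Omega_h$ in the form
\begin{align}\label{2.5}
\varphi\circ\Lambda_h=U\cdot x+\frac{\Gamma}{2\pi}\vartheta_U(x)+w,\qquad \vartheta_U(x)=\arg\big(A(U)^{-1/2}x\big).
\end{align}
The field $A(U)\nabla\vartheta_U$ is divergence free and has zero flux around the origin. With $w\in\cX$, formula \eqref{2.5} is the usual behavior of a flow with a subsonic limit at infinity \cite{FG}, and we take it as part of the definition of a smooth flow. Let $w_0$ correspond to $\varphi_0$.

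\begin{problem}\label{p1}
Given $h\in C^\infty(\pa\Omega)$, $U$ and $\Gamma$, find $\tilde h$ with $\tilde h=h$ outside the gaps, and a solution of \eqref{1.1} in $\Omega_{\tilde h}$ of the form \eqref{2.5} with $\tilde h$ in place of $h$.
\end{problem}

The two parts of Theorem \ref{thm0} have the following precise form.

\begin{theorem}\label{thm1}
Suppose that all gaps are long. For $(h,U,\Gamma)$ in a neighborhood of $(0,U_0,\Gamma_0)$ in $C^\infty(\pa\Omega)\times\R^2\times\R$, Problem \ref{p1} has a solution $(\tilde h,w)\in C^\infty(\pa\Omega)\times\cX$. It depends continuously on the data and equals $(0,w_0)$ at $(0,U_0,\Gamma_0)$.
\end{theorem}

We call a solution \emph{$\eps$-close} if $\|\tilde h\|_{H^5}+\|w-w_0\|_{\cX^5}\le\eps$. Such a solution is of class $C^3$ and is not required to be smoother.

\begin{theorem}\label{thm2}
Suppose that at least one gap is short. There is $\eps>0$ such that the following holds whenever $|U-U_0|+|\Gamma-\Gamma_0|<\eps$. In the set $\{h\in C^\infty(\pa\Omega):\|h\|_{H^5}<\eps\}$, those $h$ for which Problem \ref{p1} has an $\eps$-close solution form a closed set with empty interior in the $C^\infty$ topology. If all gaps are short, there is an integer $N$ such that, for each such $(h,U,\Gamma)$, the set of $\eps$-close solutions injects continuously into $\R^N$.
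\end{theorem}

\subsection{Continuation across the wall and tame families}

\begin{lemma}\label{lem2.4}
Each closed subarc of the open arc $\widehat{PQ}$ has a neighborhood $\mathcal O$ in $\R^2$ with the following property. Let $\varphi$, of the form \eqref{2.5}, solve $\dv m(\nabla\varphi)=0$ in $\Omega_h$, with
\[
\|h\|_{H^5}+\|w-w_0\|_{\cX^5}+|U-U_0|+|\Gamma-\Gamma_0|\le\eps .
\]
If $\eps$ is small, $\varphi$ extends to a solution in $\Omega_h\cup\mathcal O$. The extended velocity is bounded in $C^2(\mathcal O)$, and it tends in $C^1(\mathcal O)$ to the extension of $\nabla\varphi_0$ as $\eps\to0$. If $\varphi$ is smooth, so is its extension, and it depends continuously on $\varphi$ in $C^\infty$.
\end{lemma}

\begin{proof}
Near the arc, $\nabla\varphi$ solves a strictly hyperbolic system in two variables, for which curves parallel to the wall are noncharacteristic. Take Cauchy data on such a curve, slightly longer than the arc and at distance $\delta$ from the wall inside $\Omega$. By the classical theory \cite{LY}, the solution exists and is unique in a strip whose width is bounded below in terms of the $C^1$ norm of the data. It has the regularity of the data and depends continuously on them. It suffices to fix $\delta$ small compared with this width.
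\end{proof}

For coefficients we use the norms $|a|_s=\sum_{|\alpha|\le s}\sup|x|^{|\alpha|}|\pa^\alpha a|$. The words ``$a$ near $a_0$'' mean that $|a-a_0|_d$ is small, and we put $\omega_s=1+|a|_{s+d}$. The integer $d$ does not depend on $s$, and it will be increased finitely many times.

A family $T(a)$ of linear operators, defined for $a$ near $a_0$, is called \emph{tame} if $(a,z)\mapsto T(a)z$ is a smooth tame map and
\begin{align}\label{2.6}
\|T(a)z\|_s\le C_s\big(\|z\|_{s+d}+\omega_s\|z\|_d\big)\quad\text{for all }s.
\end{align}
Here $\|\cdot\|_s$ is the Sobolev norm of order $s$ in the space at hand. The family is \emph{smoothing} if moreover $\|T(a)z\|_s\le C_s\omega_s\|z\|_d$ for all $s$. Compositions of tame families are tame, and they are smoothing if one factor is. We shall use two further facts.

(T1) If a tame family is invertible and the inverse satisfies \eqref{2.6}, then the inverse is tame. Indeed it is continuous by the resolvent identity, and \cite[Theorem II.3.1.1]{Ham} applies.

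(T2) By interpolation, $\omega_i\omega_j\le C\omega_{i+j}$ and $\omega_{s-j}\|z\|_{j+d}\le C(\|z\|_{s+d}+\omega_s\|z\|_d)$. Hence inequalities of the form
\[
N_s\le C_s\Big(\|z\|_{s+d}+\omega_s\|z\|_d+\sum_{j<s}\omega_{s-j}N_j\Big)
\]
imply, by induction, the bound \eqref{2.6} for $N_s$.

\section{Solutions of the linearized problem}\label{s3}

In this section all gaps are long. For each bubble fix $\theta_O$ and a small $\eta>0$ with
\begin{align}\label{3.1}
\theta_E+\nu(E)<\theta_O-9\eta<\theta_O+9\eta<\theta_F-\nu(F).
\end{align}
In the hodograph chart define
\[
R_\delta=\{|\theta-\theta_O|\le\delta,\ q\ge c_*-\delta\},\qquad
\Delta_\delta=\{|\theta-\theta_O|\le\delta+\nu(q),\ q\ge c_*-\delta\}.
\]
For small $\eta$, the part of $\Delta_{9\eta}$ below the wall is a compact subset of the chart. By \eqref{2.2} and \eqref{3.1}, it meets the wall only in the interior of some closed subarc $G'$ of the gap. Let $\chi_G$ be a smooth function on $\pa\Omega$, with compact support in the gaps and equal to $1$ on the arcs $G'$. We allow a flux through the gaps, and we study
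\[
\cL_a:\cX\times C^\infty(\pa\Omega)\to\cZ,\qquad \cL_a(u,\mu)=\big(L_au,\ \pa_au-\pa_\tau(\chi_G\mu)\big).
\]
The values lie in $\cZ$ by the divergence theorem.

\begin{theorem}\label{thm3}
For $a$ near $a_0$, the operator $\cL_a$ has a tame family of right inverses.
\end{theorem}

\subsection{Solutions on one side of a bubble}

We first choose coordinates in which the flow accelerates everywhere except near $Q$.

\begin{lemma}\label{lem3.2}
Let $K$ be a compact subset of $B\setminus\{Q\}$. There are coordinates $(X,Y)$ and a compact neighborhood of $K$ in $\overline\Omega$ of the form
\[
\cN=\{X\le X_1,\ 0\le Y\le\sigma(X)\},\qquad \sigma'>0,
\]
such that the wall is $\{Y=0\}$ and, on $\cN$,
\begin{align}\label{3.2}
a_0=\diag(k,b),\qquad b>0,\qquad k_X<0,\qquad b_X<0 .
\end{align}
On $\cN\cap B$, the field $\pa_X$ is a positive multiple of $\pa_\theta+\ell\pa_q$ with $\kappa\ell^2<1$.
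\end{lemma}

\begin{proof}
By \eqref{2.2} there is a smooth function $e(\theta)>0$, defined for $\theta<\theta_Q$, with $e=\hat q'$ near $\theta_P$ and $\kappa(\hat q)e^2<1$. Put
\[
\lambda=\frac{\hat q'-e}{\hat q-c_*},\qquad Y=(\hat q(\theta)-q)\exp\Big(-\int_{\theta_P}^\theta\lambda\Big).
\]
The function $\lambda$ vanishes near $\theta_P$. The level curves of $Y$ have slope $dq/d\theta=\ell=\hat q'-(\hat q-q)\lambda$. In $B$ this number lies between $e$ and $\hat q'$, and $\kappa(q)\le\kappa(\hat q)$. Hence $\kappa\ell^2<1$, that is, $a_0\nabla Y\cdot\nabla Y>0$.

The integral curves of $a_0\nabla Y$ satisfy $d\theta/dq=\kappa\ell$, so $|d\theta|\le|d\nu|$ along them. Since $\theta\pm\hat\nu$ are strictly increasing, the curve through any point of $B\setminus\{Q\}$ joins the sonic arc to the wall within $B\setminus\{Q\}$. Let $X$ be constant on these curves and equal to $\theta$ on the wall. Then $(X,Y)$ are coordinates near $B\setminus\{Q\}$, and $a_0=\diag(k,b)$ with $b>0$.

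The integral curves cross the sonic arc transversally, and $\ell=e>0$ there. So both $X$ and $Y$ increase with $\theta$ along that arc. It is therefore a graph $Y=\sigma_0(X)$ with $\sigma_0'>0$, and $B$ lies below it. The function $kb=\det a_0$ has a simple zero on the graph and is negative in the bubble. Thus $k_Y>0$ and $k_X=-\sigma_0'k_Y<0$ on the graph.

Choose $X_1<\theta_Q$ with $K\subset\{X<X_1\}$. Replacing $X$ by $e^{\beta X}/\beta$ replaces $k$ and $b$ by $e^{\beta X}k$ and $e^{-\beta X}b$. For large $\beta$ we have $k_X+\beta k<0$ and $b_X-\beta b<0$ on the compact set $B\cap\{X\le X_1\}$. This gives \eqref{3.2} on that set, and hence near it. In the new variable, take $\sigma(X)=\sigma_0(X+\delta)$ with $\delta>0$ small.
\end{proof}

\begin{lemma}\label{lem3.3}
There is a tame family $S_-(a):\cY\to C^\infty(\cN)$ such that $u=S_-(a)f$ satisfies $L_au=f$ in $\cN$ and $\pa_au=0$ on $\cN\cap\pa\Omega$.
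\end{lemma}

\begin{proof}
\textbf{Step I. A symmetric system.} Write $a=(a_{ij})$ in the coordinates $(X,Y)$, and put $V=(u_X,\ a_{12}u_X+a_{22}u_Y)$. The problem becomes
\begin{align}\label{3.3}
(\bM V)_X-\bJ V_Y=(-f,0),\qquad V_2=0\ \text{ on }Y=0,
\end{align}
where
\[
\bM=\frac1{a_{22}}\begin{pmatrix}-\det a&-a_{12}\\-a_{12}&1\end{pmatrix},\qquad
\bJ=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Conversely, the second equation in \eqref{3.3} says that $V_1\,dX+(\bM V)_2\,dY$ is closed. So a solution $V$ on $\cN$ determines $u$, which we normalize by $u(P)=0$.

For $a=a_0$ we have $\bM=\diag(-k,1/b)$. By \eqref{3.2}, $\bM_X$ is uniformly positive definite on a fixed neighborhood of $\cN$ for all $a$ near $a_0$. Let $0\le\chi\le1$ be supported in that neighborhood and equal to $1$ on $\cN$. On the strip $S=\R\times[0,Y_1]$, with $Y_1$ slightly larger than $\sigma(X_1)$, define
\[
\bM^\sharp(X,Y)=\bM(X_1,Y)+\int_{X_1}^X(\chi\bM_X)(X',Y)\,dX' .
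\]
Since $\sigma$ is increasing, $\bM^\sharp=\bM$ on $\cN$. Also, for every $s\ge0$,
\begin{align}\label{3.4}
\big(s+\tfrac12\big)\bM^\sharp_X+(1-\chi)I\ge c_0I\quad\text{on }S,
\end{align}
with $c_0>0$. It suffices to solve
\begin{align}\label{3.5}
(\bM^\sharp V)_X-\bJ V_Y+(1-\chi)V=W\ \text{ in }S,\qquad V_2=0\ \text{ on }\pa S,
\end{align}
for $W\in H^\infty(S)$, and to take $W=(-\chi f,0)$.

\textbf{Step II. Solution on the strip.} Apply $\pa_X^s$ to \eqref{3.5}, multiply by $\pa_X^sV$ and integrate. The term with $\bJ$ vanishes by the boundary condition. The terms of highest order give the matrix in \eqref{3.4}. Hence
\begin{align}\label{3.6}
\|\pa_X^sV\|_{L^2}\le C_s\Big(\|W\|_s+\sum_{j<s}\omega_{s-j}\|\pa_X^jV\|_{L^2}\Big).
\end{align}
In particular the solution is unique.

For existence, let $\Pi_N$ be the orthogonal projection onto the fields whose frequencies in $X$ are at most $N$, and which are combinations of $(\cos(i\pi Y/Y_1),0)$ and $(0,\sin(i\pi Y/Y_1))$ with $i\le N$. It commutes with $\pa_X$, and its range is invariant under $\bJ\pa_Y$. On this range the projection of the operator in \eqref{3.5} is bounded, and it is coercive by \eqref{3.4}. So the projected equation has a solution $V^N$, which satisfies \eqref{3.6} uniformly in $N$. The equation also bounds $V^N_Y$ in $L^2$. A weak limit solves \eqref{3.5}.

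Since $\bJ$ is invertible, \eqref{3.5} expresses derivatives in $Y$ through derivatives in $X$. Induction on the number of derivatives in $Y$, together with \eqref{3.6} and (T2), gives $V\in H^\infty(S)$ and the estimate \eqref{2.6}. Now apply (T1).
\end{proof}

The reflection $\theta\mapsto-\theta$ gives a corresponding family $S_+(a)$ near any compact subset of $B\setminus\{P\}$.

\subsection{Solutions in a characteristic triangle}

The next lemma removes a source located in the middle of the bubble. It imposes no wall condition, but the solution reaches the wall only inside the gap.

\begin{lemma}\label{lem3.4}
There is a tame family $S_0(a)$, acting on smooth functions on $\overline\Omega$ supported in $R_\eta$, such that $S_0(a)f$ is smooth and supported in $\Delta_{8\eta}$, and $L_aS_0(a)-I$ is smoothing.
\end{lemma}

\begin{proof}
\textbf{Step I. Normal form.} Consider the cylinder on which $\theta$ has a large period and $c_*-9\eta\le q\le q_1$, with $q_1$ slightly larger than $\max\hat q$. Extend $a_0=b_0\diag(-\kappa,1)$ from $\Delta_{9\eta}\cap\overline\Omega$ to the cylinder by extending $b_0$ as a positive function. Extend $a-a_0$ and $f$ by Seeley's operator and cutoffs, keeping the support of $f$ in $R_\eta$.

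The function $\varrho=-\det a_0/(q-c_*)$ is smooth and positive. Put $t=-\det a/\varrho$. Let $r$ be constant along the integral curves of $a\nabla t$ and equal to $\theta$ on $\{t=0\}$. For $a=a_0$ we have $(r,t)=(\theta,q-c_*)$. For $a$ near $a_0$, these are coordinates on a cylinder $-5\eta\le t\le t_1$, with a fixed $t_1>\max\hat q-c_*$. They are obtained from $a$ by algebraic operations, implicit functions and the flow of a vector field. So they and the corresponding pull-backs are smooth tame in $a$ \cite[Part II]{Ham}. Since $\det a$ is invariant,
\begin{align}\label{3.7}
L_au=(bu_t)_t-t(ku_r)_r\qquad\text{with }b,k>0 .
\end{align}
The support of $f$ lies in $\{|r-\theta_O|\le2\eta,\ t\ge-2\eta\}$. Below we write $u_s=\pa_r^su$.

\textbf{Step II. The subsonic side.} We solve $L_au=f$ for $-5\eta\le t\le0$, with $u=0$ at both ends. Let
\[
\mathsf e(u)^2=\iint\big(|t|ku_r^2+bu_t^2\big)\,dr\,dt .
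\]
The Poincar\'e inequality in $t$ gives $\|u\|_{L^2}\le C\mathsf e(u)$. Differentiate \eqref{3.7} $s$ times in $r$ and test with $u_s$. Differentiation in $r$ preserves the factor $t$, so
\[
\mathsf e(u_s)\le C_s\Big(\|f\|_s+\sum_{j<s}\omega_{s-j}\mathsf e(u_j)\Big).
\]
The same bound holds uniformly for the elliptic problems with $|t|+\eps$ in place of $|t|$, and this gives existence. The equation bounds the remaining derivatives in $t$. By (T1) and (T2), the solution $u^-$ is unique, smooth up to $t=0$, and given by a tame family.

We also need a local estimate. Let $\zeta$ be a cutoff which vanishes near $\supp f$ and does not depend on $t$ near $t=0$. Let $\zeta'$ be another such cutoff, equal to $1$ near $\supp\zeta$. Then $|t|k\zeta_r^2+b\zeta_t^2\le C|t|k$. Hence, for $s\ge1$,
\[
\iint\big(|t|k\zeta_r^2+b\zeta_t^2\big)u_s^2\le C\,\mathsf e(\zeta'u_{s-1})^2 .
\]
Testing the differentiated equation with $\zeta^2u_s$ therefore gives
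\[
\mathsf e(\zeta u_s)\le C_s\sum_{j<s}\omega_{s-j}\,\mathsf e(\zeta'u_j).
\]
Starting from $\mathsf e(u)\le C\|f\|_0$ and using nested cutoffs, we obtain $\mathsf e(\zeta u_s)\le C_s\omega_s\|f\|_0$. The equation again bounds the derivatives in $t$. So $f\mapsto\zeta u^-$ is smoothing.

\textbf{Step III. The supersonic side.} We solve the Cauchy problem for $0\le t\le t_1$ with data at $t=0$. After subtracting a function linear in $t$, we may assume that the data vanish. Dividing \eqref{3.7} by $b$ gives an equation of the form
\[
u_{tt}-t(\tilde ku_r)_r+\alpha u_r+\beta u_t=\tilde f,\qquad \tilde k>0 .
\]
Replace the factor $t$ by $t_\eps=t+\eps$. The new equation is strictly hyperbolic and has a smooth solution. Put
\[
\mathsf h(u)^2=\int\Big(\frac{u_t^2}{t_\eps}+\tilde ku_r^2\Big)dr,\qquad \Box u=u_{tt}-t_\eps(\tilde ku_r)_r .
\]
Then
\[
\frac d{dt}\mathsf h(u)^2=\int\Big(2\,\Box u\,\frac{u_t}{t_\eps}-\frac{u_t^2}{t_\eps^2}+\tilde k_tu_r^2\Big)dr\le\|\Box u\|_{L^2}^2+C\mathsf h(u)^2 .
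\]
The differentiated equation gives, at each $t$,
\[
\|\Box u_s\|_{L^2}\le C_s\Big(\|\pa_r^s\tilde f\|_{L^2}+\mathsf h(u_s)+\sum_{j<s}\omega_{s-j}\mathsf h(u_j)\Big).
\]
Gronwall's inequality, (T2) and the equation now give \eqref{2.6} uniformly in $\eps$. Letting $\eps\to0$ yields a smooth solution, which propagates with speed at most $(t\tilde k)^{1/2}$. The same energy with $\eps=0$ proves uniqueness. By (T1) the solution operator is tame.

\textbf{Step IV. Gluing.} Let $\zeta_0(r,t)$ be a product cutoff which equals $1$ on $\{|r-\theta_O|\le3\eta,\ t\ge-3\eta\}$ and is supported in $\{|r-\theta_O|\le4\eta,\ t\ge-4\eta\}$. For $t\le0$ we have
\[
L_a(\zeta_0u^-)=f+f^\sharp,\qquad f^\sharp=[L_a,\zeta_0]u^- .
\]
By Step II, $f\mapsto f^\sharp$ is smoothing. Extend $f^\sharp$ to $t>0$ by Seeley's operator, which preserves this property and the support in $r$. Let $u^+$ solve $L_au^+=f+f^\sharp$ for $t\ge0$, with the Cauchy data of $\zeta_0u^-$.

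The line $t=0$ is noncharacteristic, so the equation determines all derivatives on it from the Cauchy data. Thus $\zeta_0u^-$ and $u^+$ join to a smooth function. For $a=a_0$ the propagation speed is $\nu'(q)$. Hence this function is supported in $\Delta_{8\eta}$ when $a$ is near $a_0$. Its restriction to the fluid, extended by zero, is $S_0(a)f$.
\end{proof}

\subsection{An approximate right inverse}

We recall the theory of the exterior Neumann problem. Let $\tilde a_0$ be smooth, uniformly positive definite, and equal to $a_0$ for large $|x|$. Then $u\mapsto(L_{\tilde a_0}u,\pa_{\tilde a_0}u)$ is an isomorphism from $\cX^2$ onto the pairs in $\cY^0\times H^{1/2}(\pa\Omega)$ with $\int f=\int g$. Indeed, the indicial roots at infinity are the integers, so the variational solution is a constant plus an element of $\cX^2$ \cite{LM}.

The isomorphism persists for $\tilde a$ near $\tilde a_0$. Local elliptic estimates at the wall and on dyadic annuli, with (T1) and (T2), show that the inverse is a tame family $\cZ\to\cX$. With nested cutoffs they also show that the solution is given by a smoothing family on any compact set near which the data vanish.

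\begin{lemma}\label{lem3.5}
There is a tame family $R(a):\cZ\to\cX\times C^\infty(\pa\Omega)$ such that $\cE(a)=I-\cL_aR(a)$ is smoothing, with values supported in a fixed compact set.
\end{lemma}

\begin{proof}
Let $(f,g)\in\cZ$. Since $an\cdot n>0$, the product of $-g/(an\cdot n)$, the distance to the wall and a cutoff is a function $u_1$ with $\pa_au_1=g$. Put $f_1=f-L_au_1$. We perform the next construction for each bubble and add the results.

Let $u_\pm=S_\pm(a)f_1$, defined near $B\cap\{\pm(\theta-\theta_O)\ge-\eta\}$. Let $\chi(\theta)$ equal $0$ for $\theta\le\theta_O-\eta/2$ and $1$ for $\theta\ge\theta_O+\eta/2$. Then $\bar u=(1-\chi)u_-+\chi u_+$ is defined on a neighborhood of $B$. Choose $\zeta$ supported in this neighborhood and in $\{q>c_*-\eta\}$, with $\zeta=1$ near $B$. The function $u_2=\zeta\bar u$ satisfies
\begin{align*}
L_au_2&=\zeta f_1+[L_a,\zeta]\bar u+f',\qquad f'=\zeta\,[L_a,\chi](u_+-u_-),\\
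\pa_au_2&=\bar u\,\pa_a\zeta+\zeta(u_+-u_-)\,\pa_a\chi .
\end{align*}
The mismatch $f'$ is supported in $R_\eta$. Put $u_3=-S_0(a)f'$. By Lemma \ref{lem3.4},
\[
(f,g)-\cL_a(u_1+u_2+u_3,0)=(f_2,g_2)+(0,g_3)+\text{a smoothing term},
\]
where $f_2$ and $g_2$ vanish on a fixed neighborhood of the bubbles, and $g_3$ is supported in the arcs $G'$.

On each arc $G'$, subtract from $g_3$ a multiple of a fixed bump function so that the integral becomes zero. What remains is $-\pa_\tau\mu=-\pa_\tau(\chi_G\mu)$, with $\mu$ supported in these arcs. Likewise, subtract from $f_2$ a multiple of a fixed bump function supported away from the bubbles, so that $(f_2,g_2)\in\cZ$. The subtracted terms have finite rank and are smoothing.

Finally, let $\zeta_1\ge0$ equal $1$ near the bubbles and be supported in the interior of the set where $f_2$ and $g_2$ vanish. For a large constant $C_1$, the matrix $\tilde a=a+C_1\zeta_1I$ is uniformly positive definite. Solve $L_{\tilde a}u_4=f_2$ and $\pa_{\tilde a}u_4=g_2$. Then
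\[
(f_2,g_2)-\cL_a(u_4,0)=C_1\big(\dv(\zeta_1\nabla u_4),\ \zeta_1\nabla u_4\cdot n\big),
\]
and this term is smoothing. We take $R(a)(f,g)=(u_1+u_2+u_3+u_4,\mu)$.
\end{proof}

\subsection{An exact right inverse}

We use Holmgren's theorem in the following form \cite[Theorem 8.6.5]{Hor}. Let a distribution $y$ solve a homogeneous linear equation with analytic coefficients near a point. If $y$ vanishes on one side of a noncharacteristic $C^1$ curve through that point, then it vanishes near the point. In particular, a function with noncharacteristic differential has no local maximum on $\supp y$.

\begin{lemma}\label{lem3.6}
The range of $\cL_{a_0}$ is dense in $\cZ^s$ for every $s$.
\end{lemma}

\begin{proof}
Let $\langle y,f\rangle-\langle y_b,g\rangle$ be a continuous functional on $\cY^s\times H^{s+1}(\pa\Omega)$ which vanishes on the range. We must show that $(y,y_b)$ is a multiple of $(1,1)$. Taking $u=0$ shows that $y_b$ is constant in the interior of each arc $G'$. After subtracting a multiple of $(1,1)$, we may assume that $y_b=0$ in the interior of one of them.

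Then $\langle y,L_{a_0}u\rangle=0$ for every compactly supported $u$ whose support meets the wall only in the interior of that arc. By \eqref{2.3}, a nonvanishing multiple of $y$ is a distribution in the hodograph plane, supported in $\{q\le\hat q\}$, which solves the transpose of $\cH$. It does so off the wall and also across that arc.

For $|\theta'-\theta_O|<\eta$ and $\delta>0$, consider
\[
\phi=\nu(q)-\big((\theta-\theta')^2+\delta^2\big)^{1/2}.
\]
The set $B\cap\{\phi\ge0\}$ is compact, lies in $\{q>c_*\}$, and meets the wall only in the interior of $G'$. On it $\phi_q^2-\kappa\phi_\theta^2=\kappa(1-\phi_\theta^2)>0$. So $\supp y$ does not meet this set, for otherwise $\phi$ would have a local maximum on $\supp y$. Letting $\delta\to0$, we see that $y=0$ on the supersonic side of a segment of the sonic line.

The line $q=c_*$ is noncharacteristic, so $y$ vanishes on an open subset of the subsonic region. In that region $\varphi_0$ is analytic and $y$ solves the elliptic equation $L_{a_0}y=0$, so $y$ is analytic. The region is connected, hence $y$ vanishes throughout it. By Holmgren's theorem again, $y$ vanishes near the open sonic arc of every bubble.

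In any bubble, the function $\hat\nu(\theta)-\nu(q)$ is zero on the wall and positive elsewhere. By \eqref{2.2} it is noncharacteristic for $q>c_*$. If $\supp y$ met the interior of the bubble, this function would attain a positive maximum on $\supp y$ at an interior point, which is impossible. Thus $y$ is supported on $\pa\Omega$.

Now let $(f,g)$ be any smooth pair in $\cY\times C^\infty(\pa\Omega)$. Since the wall is noncharacteristic, a finite Taylor expansion gives $u$ with $\pa_{a_0}u=g$ such that $L_{a_0}u-f$ vanishes on the wall to an order greater than $s$. It follows that $\langle y,f\rangle-\langle y_b,g\rangle=0$. Hence $(y,y_b)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $d$ large we have
\[
\|\cE(a)z\|_s\le C_s\omega_s\|z\|_d,\qquad \|(\cE(a)-\cE(a_0))z\|_0\le C|a-a_0|_d\|z\|_d .
\]
The second bound holds because the derivative of $\cE$ in $a$ is tame. Interpolating between the orders $0$ and $2d$ gives, for $|a-a_0|_{3d}\le1$,
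\begin{align}\label{3.8}
\|(\cE(a)-\cE(a_0))z\|_d\le C|a-a_0|_d^{1/2}\|z\|_d .
\end{align}

By Lemma \ref{lem3.5}, $\cE(a_0)$ is compact on $\cZ^d$, so $I-\cE(a_0)$ is Fredholm of index zero. By Lemma \ref{lem3.6} there are finitely many $\Upsilon_i\in\cX\times C^\infty(\pa\Omega)$ such that the $\cL_{a_0}\Upsilon_i$ form a basis of a complement of its range. Choose equally many functionals $l_i$ on $\cZ^d$, dual to a basis of its kernel. Replace $R(a)$ by $R(a)+\sum_il_i(\cdot)\Upsilon_i$. The new $\cE(a)$ is still smoothing and satisfies \eqref{3.8}, and now $I-\cE(a_0)$ is invertible on $\cZ^d$.

By \eqref{3.8}, $I-\cE(a)$ has a uniformly bounded inverse on $\cZ^d$ for $a$ near $a_0$. If $z'=(I-\cE(a))^{-1}z$, then $z'=z+\cE(a)z'$. Therefore
\[
\|z'\|_s\le\|z\|_s+C_s\omega_s\|z\|_d\quad\text{for all }s.
\]
By (T1), $R(a)(I-\cE(a))^{-1}$ is a tame family, and it is a right inverse of $\cL_a$.
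\end{proof}

\section{Solutions in the physical plane}\label{s4}

\subsection{Existence for long gaps}

We use the following form of the Nash--Moser theorem \cite[Theorem III.1.1.3]{Ham}. Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space into another such space. Suppose that $D\mathcal P$ has a smooth tame family of right inverses. Then, for each $z_0$ in its domain, $\mathcal P$ has a smooth tame right inverse near $\mathcal P(z_0)$ which sends $\mathcal P(z_0)$ to $z_0$.

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\varphi$ given by \eqref{2.5}, pull the mass flux back to $\Omega$:
\[
m_h=\det(D\Lambda_h)\,(D\Lambda_h)^{-1}\,m\big((D\Lambda_h)^{-T}\nabla(\varphi\circ\Lambda_h)\big).
\]
Define
\[
\mathcal F(h,U,\Gamma;w,\mu)=\big(\dv m_h,\ m_h\cdot n-\pa_\tau(\chi_G\mu)\big).
\]
For large $|x|$, the field $m_h$ is the sum of $m(U)$, $\frac\Gamma{2\pi}A(U)\nabla\vartheta_U$, $A(U)\nabla w$ and a quadratic remainder of order $|x|^{-2}$. The first two terms are divergence free and have zero flux. So $\mathcal F$ takes values in $\cZ$. It is a nonlinear differential operator, smooth tame by the usual product and composition estimates, and $\mathcal F(0,U_0,\Gamma_0;w_0,0)=0$.

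The derivative of $\mathcal F$ in $(w,\mu)$ is exactly $\cL_a$, where
\[
a=\det(D\Lambda_h)\,(D\Lambda_h)^{-1}\,\big(A(\nabla\varphi)\circ\Lambda_h\big)\,(D\Lambda_h)^{-T}.
\]
This matrix is a smooth tame function of $(h,U,\Gamma,w)$, and it equals $a_0$ at the base point. By Theorem \ref{thm3}, the Nash--Moser theorem applies to the map
\[
(h,U,\Gamma,w,\mu)\mapsto(h,U,\Gamma,\mathcal F).
\]
We obtain a solution $(w,\mu)$ of $\mathcal F=0$ for all $(h,U,\Gamma)$ near $(0,U_0,\Gamma_0)$. It depends continuously on the data and equals $(w_0,0)$ at the base point.

We now have a smooth flow in $\Omega_h$ whose flux through the wall is $\pa_\tau(\chi_G\mu)\,d\tau$. Its stream function $\psi$ is single valued, and we normalize it so that $\psi\circ\Lambda_h=\pm\chi_G\mu$ on $\pa\Omega$. Continue the flow across the closed gaps by Lemma \ref{lem2.4}. Near them, $\psi$ is $C^1$ close to the stream function of $\varphi_0$. The latter vanishes on $\pa\Omega$ and has normal derivative $\pm\rho q\ne0$ there.

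By the implicit function theorem, the zero set of $\psi$ near the closed gaps is the normal graph of a smooth function $\tilde h$, which depends continuously on the data. Wherever $\chi_G\mu=0$ we have $\tilde h=h$. Put $\tilde h=h$ on the rest of $\pa\Omega$. Then $\pa\Omega_{\tilde h}$ is a streamline, and $\varphi$ solves \eqref{1.1} in $\Omega_{\tilde h}$.
\end{proof}

\subsection{Rigidity for short gaps}

The basic estimate requires only one derivative of the coefficients. It can therefore be applied to the difference of two nonlinear solutions.

\begin{lemma}\label{lem4.1}
Let $G$ be a short gap under $B$. There are arbitrarily small compact neighborhoods $D\subset D'$ of $B$ in $\overline\Omega$, with Lipschitz boundaries, and constants $\delta,C>0$ with the following property. If $\|a-a_0\|_{C^1(D')}\le\delta$ and $u\in C^2(D')$ satisfies $L_au=0$ in $D'$ and $\pa_au=0$ on $(D'\cap\pa\Omega)\setminus G$, then
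\begin{align}\label{4.1}
\|\nabla u\|_{L^2(D)}\le C\|u\|_{L^2(D')} .
\end{align}
\end{lemma}

\begin{proof}
For a vector field $Z$, a function $\lambda$ and a solution of $L_au=0$, one has
\begin{multline}\label{4.2}
\dv\big(2(Zu)\,a\nabla u-(a\nabla u\cdot\nabla u)Z+\lambda u\,a\nabla u\big)\\
=\cQ_Z(\nabla u)+\lambda\,a\nabla u\cdot\nabla u+u\,a\nabla u\cdot\nabla\lambda,
\end{multline}
where
\[
\cQ_Z(\xi)=2a\xi\cdot\nabla_x(Z\cdot\xi)-(Za)\xi\cdot\xi-(\dv Z)\,a\xi\cdot\xi .
\]
In the first two steps we take $a=a_0$ and put $\mathfrak p(\xi)=a_0\xi\cdot\xi$. On $\{\mathfrak p=0\}$, the form $\cQ_Z$ is the Poisson bracket of $\mathfrak p$ and $Z\cdot\xi$. Its sign there does not depend on the coordinates or on a positive factor in $\mathfrak p$. So we may compute it with $\mathfrak p=\xi_2^2-\kappa\xi_1^2$ in the coordinates $(\theta,q)$.

\textbf{Step I. The field $Z$.} We construct $Z$ near $B$, tangent to the wall and zero on $\overline G$, with $\cQ_Z>0$ on all nonzero characteristic covectors over $B$.

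Choose a smooth function $\tilde\nu(q)$, zero for $q\le c_*$ and uniformly close to $\nu$, with $0\le\tilde\nu'\le\nu'$. Since $G$ is short, there are numbers $\theta_1,\theta_2$ with
\[
\theta_F-\tilde\nu(F)<\theta_2<\theta_1<\theta_E+\tilde\nu(E).
\]
They lie between $\theta_P$ and $\theta_Q$. Let $\chi$ be a smooth nonincreasing function which is positive exactly on $(-\infty,0)$ and vanishes on $[0,\infty)$. Put
\[
\chi_-=\chi(\theta+\tilde\nu-\theta_1),\qquad \chi_+=\chi(\theta_2-\theta+\tilde\nu).
\]
By \eqref{2.2}, both functions vanish on $\overline G$.

Let $Z_-=\pa_X$ be the field of Lemma \ref{lem3.2} for $K=B\cap\{\theta\le\theta_1\}$. By \eqref{3.2}, $\cQ_{Z_-}$ is positive definite. On $\{\mathfrak p=0\}$,
\[
\cQ_{\chi_-Z_-}=\chi_-\cQ_{Z_-}+2(a_0\xi\cdot\nabla\chi_-)(Z_-\cdot\xi).
\]
The last term is a nonnegative multiple of $(\kappa\xi_1-\tilde\nu'\xi_2)(\xi_1+\ell\xi_2)$. This product is nonnegative, because $|\xi_2|=\sqrt\kappa\,|\xi_1|$, $\tilde\nu'\le\sqrt\kappa$ and $\kappa\ell^2<1$. The same holds for $\chi_+Z_+$, where $Z_+$ is the reflected field.

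So $Z_1=\chi_-Z_-+\chi_+Z_+$ satisfies $\cQ_{Z_1}\ge0$ on nonzero characteristic covectors, with strict inequality except over $K_0=B\cap\{\chi_-=\chi_+=0\}$. On $K_0$ we have $2\tilde\nu\ge\theta_1-\theta_2$, so $K_0$ is a compact subset of $\{q>c_*\}$.

The field $Z_0=-(\hat q-q)e^{-\beta q}\pa_q$ vanishes on the wall. For $\xi_2=\pm\sqrt\kappa\,\xi_1$, its bracket equals
\[
\xi_1^2e^{-\beta q}\big[2\kappa(1\pm\sqrt\kappa\,\hat q')+(\hat q-q)(2\beta\kappa-\kappa')\big].
\]
By \eqref{2.2}, this is positive over $K_0$ for large $\beta$. By compactness, $Z=Z_1+\delta_0Z_0$ has the required properties for small $\delta_0>0$. We cut $Z$ off in the subsonic region so that it is supported in $D$.

\textbf{Step II. The function $\lambda$.} A quadratic form on $\R^2$ which is positive on the nonzero zeros of $\mathfrak p$ becomes positive definite after adding a suitable multiple of $\mathfrak p$. Hence at each point of $D'$ there is a number $\lambda$ with $\cQ_Z+\lambda\mathfrak p>0$.

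At a point of $\overline G$ we may take $\lambda=0$. To see this, let $\xi,\xi'$ be two independent characteristic covectors. Since $Z=0$ at the point, the polarization of $\cQ_Z$ at $(\xi,\xi')$ equals $(\operatorname{tr}DZ-\dv Z)\,a_0\xi\cdot\xi'=0$. So $\cQ_Z$ is diagonal in this basis, and positive definite.

A partition of unity now gives a smooth $\lambda$, zero on $\overline G$, with $\cQ_Z+\lambda\mathfrak p$ positive definite on $D'$. This remains true for $a$ close to $a_0$ in $C^1$.

\textbf{Step III. Integration.} Let $\zeta=1$ on $D$, with support in the relative interior of $D'$. Integrate \eqref{4.2} with $\lambda\zeta^2$ in place of $\lambda$. The boundary terms vanish, because $Z\cdot n=0$ on the wall, $\pa_au=0$ off $G$, and $Z=0$, $\lambda=0$ on $G$. We obtain $\int\zeta^2|\nabla u|^2\le C\int\zeta|u||\nabla u|$, which proves \eqref{4.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
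The set of solvable $h$ is closed. Indeed, a sequence of $\eps$-close solutions has a subsequence converging weakly in $H^5\times\cX^5$ and locally in $C^2$, and the limit is an $\eps$-close solution.

\textbf{Step I. The difference of two flows.} Let $G$ be a short gap. Choose short gaps $G_1,G_2$ with $\overline G\subset G_1$ and $\overline{G_1}\subset G_2$. Fix $(h,U,\Gamma)$, and consider all $\eps$-close flows whose walls agree with $h$ near this bubble outside $G_1$.

Put $h_*=h+C\eps\beta$, where $\beta\ge0$ is supported in $G_2$ and equals $1$ on $G_1$. For a suitable $C$, near the bubble, $\Omega_{h_*}$ contains the domains of all these flows. By Lemma \ref{lem2.4} they extend to $\Omega_{h_*}$ there if $\eps$ is small.

For two such flows, $u=(\varphi_1-\varphi_2)\circ\Lambda_{h_*}$ satisfies $L_au=0$, and $\pa_au=0$ off $G_2$. Here $a$ is the pull-back of
\[
\int_0^1A\big(\nabla\varphi_2+t\nabla(\varphi_1-\varphi_2)\big)\,dt,
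\]
which is $C^1$ close to $a_0$. So \eqref{4.1} holds. By Rellich's theorem there is a finite rank projection $\Pi$ in $L^2(D)$ such that $\|u-\Pi u\|_{L^2(D)}$ is at most a small multiple of $\|\nabla u\|_{L^2(D)}$. Therefore
\[
\|\nabla u\|_{L^2(D)}\le C\big(\|\Pi u\|_{L^2(D)}+\|u\|_{C^0(D'\setminus D)}\big).
\]
Since $\nabla u$ is uniformly Lipschitz, $\|\nabla u\|_{C^0(D)}\le C\|\nabla u\|_{L^2(D)}^{1/2}$. The two walls are the zero sets of the stream functions, whose normal derivatives are bounded below. Hence
\begin{align}\label{4.3}
\|\tilde h_1-\tilde h_2\|_{C^0(G_1)}\le C\big(\|\Pi u\|_{L^2(D)}+\|u\|_{C^0(D'\setminus D)}\big)^{1/2}.
\end{align}

\textbf{Step II. Counting.} Near the closure of $D'\setminus D$ the flows are uniformly subsonic, and the wall is fixed and smooth. By Schauder estimates, the potentials are uniformly bounded there in $C^k$ for every $k$. A bounded set in $C^k$ of a plane region can be covered by $\exp(C_k\delta^{-2/k})$ sets of diameter $\delta$ in $C^0$ \cite{KT}. A bounded set in the range of $\Pi$ needs only a power of $1/\delta$ such sets. By \eqref{4.3}, a family of these flows whose walls are pairwise at distance at least $t$ in $C^0(G_1)$ has at most $\exp(C_kt^{-4/k})$ members.

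Suppose that all profiles in a $C^\infty$ neighborhood of $h$ are solvable. This neighborhood contains a ball of $C^l$, intersected with $C^\infty$, for some $l\ge1$. In a fixed subarc of $G_1\setminus\overline G$ place disjoint bumps of height $t$ and width $Ct^{1/l}$, with $C$ large. Adding them to $h$ with arbitrary signs gives at least $\exp(c_0t^{-1/l})$ profiles in the ball. The corresponding flows belong to the family of Step I. Their walls are pairwise at distance at least $t$, because the correction does not act outside the gaps. For $k>4l$ and small $t$ this is a contradiction. So the set of solvable $h$ has empty interior.

\textbf{Step III. All gaps short.} Carry out Step I at every bubble, for two solutions with the same data. Then $u$ is single valued in $\Omega$ and equals $w_1-w_2$ for large $|x|$. Test $L_au=0$ with $\zeta^2u$, where $\zeta$ vanishes near the bubbles and equals $1$ outside the sets $D$. There is no contribution from infinity. Together with \eqref{4.1}, this gives $\|\nabla u\|_{L^2(\Omega)}\le C\|u\|_{L^2(K)}$, where $K$ is the part of $\Omega$ in a large disc.

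Rellich's theorem yields $\|\nabla u\|_{L^2(\Omega)}\le C\|\Pi_Ku\|_{L^2(K)}$ for a fixed projection $\Pi_K$ of finite rank $N$. Thus $\Pi_K(\varphi\circ\Lambda_{h_*}-U\cdot x-\frac\Gamma{2\pi}\vartheta_U)$ determines the velocity, and hence the wall.
\end{proof}

\subsection{Existence of regular flows}\label{s4.3}

We finally show that the hypothesis of Theorem \ref{thm0} is not empty. The construction is of the classical hodograph type \cite{Cherry,Lighthill}.

\begin{lemma}\label{lem4.2}
For every $\gamma>1$ and every sufficiently small $U\ne0$, there is a regular flow with free stream $U$ and circulation $2\pi$ past a strictly convex profile.
\end{lemma}

\begin{proof}
The function $-\theta$ solves $\cH\Phi=0$. It is the Legendre transform of the vortex with $q=1/|x|$. We move its pole from $v=0$ to $v=U$. Fix $q_0<c_*<q_1$, with $M^2\le1/2$ for $q\le q_0$ and $\rho(q_1)>0$.

\textbf{Step I. The subsonic part.} Put $\Theta(v)=\arg\big((\cof A(U))^{-1/2}(v-U)\big)$. Then $|D^k\cH\Theta|\le C_k|v-U|^{-1-k}$, and $\cH\Theta\to0$ in $L^{8/5}$ of the disc $|v|<q_0$ as $U\to0$. Solve
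\[
\cH\Psi=\cH\Theta\ \text{ for }|v|<q_0,\qquad \Psi=\Theta-\theta\ \text{ for }|v|=q_0 .
\]
As $U\to0$, we have $\Psi\to0$ in $W^{2,8/5}\subset C^{3/4}$, and in $C^\infty$ away from the origin. Scaled interior estimates give $|D^k\Psi|\le C_k|v-U|^{3/4-k}$ for $k\ge1$. Since $D^2\Theta$ is nonsingular and homogeneous of degree $-2$ in $v-U$, the solution $\Phi=\Psi-\Theta$ satisfies $\det D^2\Phi<0$ for $v\ne U$ when $U$ is small.

\textbf{Step II. Continuation.} For $|U|<q\le q_0$ write $\Phi+\theta=\sum f_k(q)e^{ik\theta}$, so that $f_k(q_0)=0$. In the variable $t=\log(q_0/q)$, each $f_k$ solves
\[
f_{tt}+M^2f_t=(1-M^2)k^2f .
\]
Comparison with $f_{tt}+\frac12f_t=\frac12k^2f$ gives, for $|U|<r\le q_0/2$,
\[
|f_k'(q_0)|\le C(1+|k|)(r/q_0)^{|k|/2}|f_k(r)| .
\]
On $[q_0,q_1]$, solutions of the same equation grow at most by a factor $Ce^{C|k|}$. Fix $r$ so small that the decay dominates this growth. The series then continues $\Phi$ to $|v|\le q_1$, and $\Phi+\theta\to0$ in $C^\infty$ on $r\le|v|\le q_1$ as $U\to0$.

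The map $x=\nabla\Phi(v)$ is a local diffeomorphism, tends to infinity as $v\to U$, and is $C^1$ close to $-\nabla\theta$ near $|v|=q_1$. A degree count for $x/|x|^2$ shows that it maps the punctured disc diffeomorphically onto the exterior of a Jordan curve. By \eqref{2.4}, $\varphi=x\cdot v-\Phi$ solves the potential equation there, with $\det D^2\varphi\ne0$. The bounds on $\Psi$ give
\[
\varphi=U\cdot x+\vartheta_U+\text{const}+O(|x|^{-3/4}),
\]
with the corresponding bounds for derivatives. So \eqref{2.5} holds with $\Gamma=2\pi$, and the stream function $\psi$ is single valued.

\textbf{Step III. The profile.} The sonic line is a closed curve near the circle $|x|=1/c_*$. The streamlines near it are closed and strictly convex, since the flow is close to the vortex there.

The sonic line is not a streamline. Indeed, $\rho v\otimes v+pI$ is divergence free, and its flux through a closed streamline with constant pressure is zero. By \eqref{2.5}, its flux at infinity is the Kutta--Joukowski force, whose magnitude is $\rho(|U|)\,|U|\,\Gamma\ne0$.

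So $\psi$ is not constant on the sonic line. By Sard's theorem, some streamline meets the sonic line and crosses it transversally at every intersection. Take this streamline as the profile. Both curves are polar graphs, so the set $\{q\ge c_*\}$ outside the profile consists of finitely many bubbles with the required properties.
\end{proof}

\end{document}
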